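\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kA}{\mathfrak{A}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\boldsymbol{a}}
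\newcommand{\bl}{\boldsymbol{\lambda}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}

\title[Approaching the density hypothesis]{A $\GL_n$ zero density estimate approaching the density hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kF_n(Q)$ be the family of cuspidal automorphic representations of $\GL_n$ over a number field with analytic conductor at most $Q$. We prove unconditionally that for $\sigma>\frac34$, the $L$-functions of this family have $O(|\kF_n(Q)|^{A(1-\sigma)+\epsilon})$ zeros of bounded height in $\re(s)\geq\sigma$, with $A=2+\frac{8}{n+1}$. As $n\to\infty$, this tends to the value $A=2$ of the density hypothesis, whereas the best previous value tends to $\frac{6}{3-2\sigma}>4$. We obtain estimates of the same strength for Rankin--Selberg twists and for exceptions to the Ramanujan conjecture. They follow from a large values theorem for arbitrary families, in which the large values themselves force an improvement of the large sieve.
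\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Fix a number field $F$, with adele ring $\mathbb{A}_F$, ring of integers $\mathcal{O}_F$, and absolute norm $\N$. We write $\kF_n$ for the set of cuspidal automorphic representations of $\GL_n(\mathbb{A}_F)$ whose central character is unitary and trivial on the diagonal copy of the positive reals. Each $\pi\in\kF_n$ has an $L$-function $L(s,\pi)=\sum_{\kn}\lambda_\pi(\kn)\N\kn^{-s}$ and an analytic conductor $C(\pi)$ \cite{IS}. For large $Q$, the family $\kF_n(Q)=\{\pi\in\kF_n\colon C(\pi)\leq Q\}$ satisfies
\begin{equation}
\label{eqn:size}
Q^{n+1}\ll|\kF_n(Q)|\ll Q^{2n+\epsilon}.
\end{equation}
The lower bound, which is expected to be sharp, is due to Brumley and Mili\'cevi\'c \cite{BM}, and the upper bound to Brumley, Thorner, and Zaman \cite[Theorem A.1]{BTZ}.

Consider first a set $\cS$ of primitive Dirichlet characters of conductor at most $Q$. Suppose that a Dirichlet polynomial with bounded coefficients, whose length $M$ is a power of $Q$, has size at least $M^\sigma$ at every character in $\cS$. Choose $k$ with $Q^2\leq M^k<MQ^2$. The classical large sieve \cite[Theorem 7.13]{IK}, applied to the $k$-th power of the polynomial, gives
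\begin{equation}
\label{eqn:GL1}
|\cS|\ll Q^{\epsilon}(MQ^2)^{2(1-\sigma)}.
\end{equation}
Large values estimates of this kind underlie the classical zero density theorems \cite{Montgomery}. Here $Q^2$ is the size of the family, and $2(1-\sigma)$ is the exponent of the density hypothesis.

For $n\geq2$, Duke and Kowalski \cite{DK} obtained a large sieve under the generalized Ramanujan conjecture (GRC). This hypothesis was removed by Brumley \cite{Brumley} for $n\leq4$ and by Thorner and Zaman \cite{TZ} for all $n$. For $\cS\subseteq\kF_n(Q)$, put
\[
X(\cS)=\max_{\pi,\pi'\in\cS}C(\pi\times\tilde\pi')^{1/2}.
\]
Pascadi and Thorner \cite[Theorem 1.1]{PT} sharpened these inequalities to
\begin{equation}
\label{eqn:PT_sieve}
\sum_{\pi\in\cS}\Big|\sum_{\N\kn\leq N}\alpha(\kn)\lambda_\pi(\kn)\Big|^2\ll(NQ)^\epsilon\big(N+X(\cS)|\cS|\big)\sum_{\N\kn\leq N}|\alpha(\kn)|^2.
\end{equation}
Because of the factor $|\cS|$, this detects values of size $N^\sigma$ only when $N^{2\sigma-1}>X(\cS)$. The most that one can expect from it is therefore a bound of size $X(\cS)^{2(1-\sigma)/(2\sigma-1)}$ for $|\cS|$.

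Our first result removes the denominator $2\sigma-1$ when $\sigma>\frac34$. It involves the number $K(\cS)$ of \emph{types} that occur in $\cS$. The type of $\pi$, defined in Section \ref{subsec:types}, records the Langlands parameters at the finite places up to unramified twists of their summands, and those at the infinite places up to $O(1)$. By \eqref{eqn:BH} and Lemma \ref{lem:types},
\begin{equation}
\label{eqn:XK}
X(\cS)\ll Q^n,\qquad K(\cS)\ll Q^{2+\epsilon}.
\end{equation}
It is essential that the second exponent does not depend on $n$.

\begin{theorem}
\label{thm:LV}
Fix $n\geq2$, $\frac34<\sigma\leq1$, and $\epsilon,\eta>0$. Let $Q^\eta\leq M\leq Q^{1/\eta}$, and let $\alpha(\kn)$ be complex numbers with $\sum_{\N\kn\leq M}|\alpha(\kn)|^2\leq M$. If $\cS\subseteq\kF_n(Q)$ and
\[
\Big|\sum_{\N\kn\leq M}\alpha(\kn)\lambda_\pi(\kn)\Big|\geq M^\sigma\qquad\text{for all $\pi\in\cS$,}
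\]
then
\[
|\cS|\ll Q^\epsilon\big(M\,X(\cS)\,K(\cS)^{\frac{1}{2\sigma-1}}\big)^{2(1-\sigma)}.
\]
\end{theorem}

\begin{remarks}~
\begin{enumerate}[1.]
\item By \eqref{eqn:XK}, the bound is $O(Q^{\epsilon}(MQ^{n+4})^{2(1-\sigma)})$. The exact analogue of \eqref{eqn:GL1} would have $Q^{n+1}$ in place of $Q^{n+4}$.
\item The large sieve constant ``length plus family size'' that gives \eqref{eqn:GL1} is known to fail for some natural automorphic families \cite{IL}. We improve the large sieve only for the set on which the polynomial is large. The idea is described in Section \ref{subsec:strategy}.
\end{enumerate}
\end{remarks}

We turn to zeros. Let $N_\pi(\sigma,T)$ be the number of zeros $\beta+i\gamma$ of $L(s,\pi)$ with $\beta\geq\sigma$ and $|\gamma|\leq T$, counted with multiplicity. The generalized Riemann hypothesis asserts that there are none when $\sigma>\frac12$. A zero-free half-plane has recently been announced for Dirichlet $L$-functions \cite{OpenAI}, but none is known for general $\pi$ with $n\geq2$. The standard substitute is an estimate
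\begin{equation}
\label{eqn:A}
\sum_{\pi\in\kF_n(Q)}N_\pi(\sigma,T)\ll_T|\kF_n(Q)|^{A(1-\sigma)+\epsilon}.
\end{equation}
The density hypothesis in the conductor aspect is the statement that $A=2$ is admissible for $\frac12\leq\sigma\leq1$. No smaller constant is possible at $\sigma=\frac12$.

Kowalski and Michel \cite{KM} proved an estimate of this kind assuming progress towards GRC. The first unconditional one for all $n$ is the log-free estimate of Thorner and Zaman \cite[Theorem 1.2]{TZ}, which gives $A=10^7n^3$. Humphries and Thorner \cite{HT} reduced this to $A=7.1n$, and Pascadi and Thorner \cite[Corollary 1.4]{PT} to
\begin{equation}
\label{eqn:PT_A}
A=\frac{6-\frac{1}{n+1}}{3-2\sigma}.
\end{equation}
Our main result shows that throughout $\sigma>\frac34$, the constant in \eqref{eqn:A} tends to $2$ as $n\to\infty$.

\begin{theorem}
\label{thm:ZDE}
Fix $n\geq2$, $\frac34<\sigma\leq1$, and $\epsilon>0$. For $Q,T\geq1$,
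\begin{equation}
\label{eqn:ZDE}
\sum_{\pi\in\kF_n(Q)}N_\pi(\sigma,T)\ll(QT^{n[F:\Q]})^{2(n+c)(1-\sigma)+\epsilon},\qquad c=\frac{1}{2\sigma}+\frac{2}{2\sigma-1}<5.
\end{equation}
In particular, \eqref{eqn:A} holds with $A=2+\frac{8}{n+1}$. If $\sigma\geq1-\frac{1}{4n+8}$, then \eqref{eqn:ZDE} holds with $c=1$, and so \eqref{eqn:A} holds with $A=2$.
\end{theorem}

\begin{remarks}~
\begin{enumerate}[1.]
\item In the $Q$-aspect, \eqref{eqn:ZDE} is stronger than \eqref{eqn:PT_A} for every $n\geq3$ and every $\frac34<\sigma<1$.
\item We do not prove the full density hypothesis. The method gives nothing for $\sigma\leq\frac34$, and for fixed $n$ it reaches $A=2$ only in the stated range near $1$. The estimate is not log-free, and we have not optimized the dependence on $T$.
\end{enumerate}
\end{remarks}

The proof applies to arbitrary subfamilies and to Rankin--Selberg twists. Define $N_{\pi\times\pi_0}(\sigma,T)$ in the same way as $N_\pi(\sigma,T)$.

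\begin{theorem}
\label{thm:ZDE_general}
Fix $n\geq2$, $\pi_0\in\kF_{n_0}$, $\frac34<\sigma\leq1$, and $\epsilon>0$. If $\cS\subseteq\kF_n(Q)\setminus\{\tilde\pi_0\}$ and $T\geq1$, then
\[
\sum_{\pi\in\cS}N_{\pi\times\pi_0}(\sigma,T)\ll Q^\epsilon T^{1+\epsilon}\Big((QT^{n[F:\Q]})^{\frac{n_0}{2\sigma}}X(\cS)K(\cS)^{\frac{1}{2\sigma-1}}\Big)^{2(1-\sigma)}.
\]
\end{theorem}

For the full family, this gives the analogue of \eqref{eqn:A} with $A=2+\frac{2n_0+6}{n+1}$. Our last application counts exceptions to GRC. Let $\alpha_{1,\pi}(\kp),\ldots,\alpha_{n,\pi}(\kp)$ be the local roots of $L(s,\pi)$ at a prime ideal $\kp$.

\begin{theorem}
\label{thm:GRC}
Fix $n\geq2$, a prime ideal $\kp$, $\frac14<\theta\leq\frac12$, and $\epsilon>0$. If $\cS\subseteq\kF_n(Q)$, then
\[
\#\{\pi\in\cS\colon\max_j|\alpha_{j,\pi}(\kp)|\geq\N\kp^\theta\}\ll Q^\epsilon\big(X(\cS)K(\cS)^{\frac{1}{2\theta}}\big)^{1-2\theta}.
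\]
\end{theorem}

Lichtman and Pascadi \cite{LP} (see also \cite{PT}) obtained the bound $Q^\epsilon X(\cS)^{(1-2\theta)/(2\theta)}$. As an example, let $F=\Q$, and let $\cS$ consist of the $\pi$ of prime conductor $q$ with trivial central character and bounded archimedean parameters. The parameter at $q$ is the sum of an unramified twist of the two-dimensional Steinberg parameter and $n-2$ unramified characters. Hence $K(\cS)\ll1$ and $X(\cS)\asymp q^{n-1}$, which is the expected size of the family. Theorems \ref{thm:ZDE_general} and \ref{thm:GRC} give
\[
q^{2(n-\frac13)(1-\sigma)+\epsilon}\qquad\text{and}\qquad q^{(n-1)(1-2\theta)+\epsilon}
\]
as bounds for the number of zeros of bounded height and for the number of exceptions. The second may be compared with $q^{(n-1)(1-2\theta)/(2\theta)+\epsilon}$ from \cite{LP} and $q^{n-1-4\theta+\epsilon}$ from Blomer's work \cite{Blomer}. For families of fixed level, Blomer and Thorner \cite{BT} use the relative trace formula to count zeros near the critical line, a range that is complementary to ours.

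\subsection*{Notation}
Implied constants may depend on $F$, on the ranks, and on everything declared to be fixed. The number $\epsilon>0$ is arbitrarily small, and $d(\kn)$ is the number of ideal divisors of $\kn$. For matrices, $\|\cdot\|$ is the $\ell^2$ operator norm, $U\circ V$ is the entrywise product, and $U\preceq V$ means that $V-U$ is positive semidefinite.

\subsection*{Overview of the paper}
Section \ref{sec:L} collects facts about $L$-functions, counts types, and shows that root numbers separate on pairs of types. Section \ref{sec:positivity} proves a matrix inequality for Rankin--Selberg coefficients. Theorem \ref{thm:LV} is proved in a more general form in Section \ref{sec:LV}, and the other theorems are deduced in Section \ref{sec:ZDE}.

\section{Properties of $L$-functions}
\label{sec:L}

Let $\kA_n$ be the set of all cuspidal automorphic representations of $\GL_n(\mathbb{A}_F)$ with unitary central character. Put $\pi[t]=\pi\otimes|\det|^{it}$. Every element of $\kA_n$ is uniquely of the form $\pi[t]$ with $\pi\in\kF_n$ and $t\in\R$.

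\subsection{Local parameters and types}
\label{subsec:types}

For each place $v$, choose a set $\mathcal{T}_v$ of unitary representatives for the irreducible representations of the Weil group of $F_v$, modulo twists by the characters $|\cdot|_v^u$ with $u\in\CC$. We require that $\mathcal{T}_v$ contain the trivial representation. For complex $v$ we take the characters $(z/|z|)^k$ with $k\in\Z$. For real $v$ we take $1$, $\mathrm{sgn}$, and the representations $\rho_k$ induced from $(z/|z|)^k$ with $k\geq1$.

The local Langlands correspondence \cite{HarrisTaylor,Henniart}, which preserves $L$- and $\epsilon$-factors of pairs, attaches to the component at $v$ of $\pi\in\kA_n$ a parameter
\begin{equation}
\label{eqn:parameter}
\bigoplus_i\tau_i|\cdot|_v^{u_i}\otimes\Sp(m_i),\qquad\tau_i\in\mathcal{T}_v,\quad u_i\in\CC.
\end{equation}
Here $\Sp(m)$ is the $m$-dimensional irreducible representation of $\mathrm{SU}_2$, and $m_i=1$ if $v\mid\infty$. The parameter of the contragredient $\tilde\pi$ is the complex conjugate of \eqref{eqn:parameter}. By Luo, Rudnick, and Sarnak \cite{LRS} and M\"uller and Speh \cite{MS}, at every place we have
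\begin{equation}
\label{eqn:LRS}
|\re(u_i)|\leq\tfrac12-\delta_n,\qquad\delta_n=(n^2+1)^{-1}.
\end{equation}

The \emph{type} of $\pi$ consists of the multisets $\{(\tau_i,m_i)\}$ at all finite places and the multisets $\{(\tau_i,\lfloor\im(u_i)\rfloor)\}$ at all infinite places. We number the summands in \eqref{eqn:parameter} so that these data agree index by index for all representations of a given type.

Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. By the duplication formula, $L(s,\pi_\infty)$ is a product of $n[F:\Q]$ factors $\Gamma_\R(s+\kappa)$. If $\kq_\pi$ is the conductor of $\pi$ and $D_F$ is the absolute discriminant, we set
\[
C(\pi)=D_F^n\,\N\kq_\pi\prod_\kappa(3+|\kappa|).
\]
This agrees with the usual definitions up to a bounded factor.

\begin{lemma}
\label{lem:types}
The $\pi\in\kA_n$ with $C(\pi)\leq Q$ belong to $O(Q^{2+\epsilon})$ types.
\end{lemma}

\begin{proof}
Write $c(\cdot)$ for the conductor exponent. We first show that, uniformly in $\kp$, there are $O(\N\kp^j)$ elements $\tau\in\mathcal{T}_\kp$ with $\dim\tau\leq n$ and $c(\tau)\leq j$.

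Such a $\tau$ is induced from a primitive representation $\rho$ of the Weil group of an extension $E/F_\kp$ of degree at most $n$. There are $O(1)$ choices for $E$, and $f\,c(\rho)\leq j$, where $f$ is the residue degree of $E/F_\kp$. If the residue characteristic exceeds $n$, then $\rho$ is a character $\chi$ (see \cite[Section 2.2]{Tate}). At the finitely many other primes, the projective image of $\rho$ is finite and primitive, so it has bounded order by Jordan's theorem. As $E$ has finitely many extensions of each degree, $\rho=\rho'\otimes\chi$ with $\rho'$ in a finite list and $\chi$ a character. Here $c(\chi)\leq c(\rho)+O(1)$, because $c(\rho'\otimes\chi)=c(\chi)\dim\rho'$ once $c(\chi)$ is large. In either case there are $O(\N\kp^j)$ choices for the restriction of $\chi$ to the units of $E$. These data determine $\tau$ up to unramified twist, which proves the claim.

Since $c(\tau\otimes\Sp(m))\geq c(\tau)$, there are $O((j+1)^n\N\kp^j)$ multisets $\{(\tau_i,m_i)\}$ of total conductor exponent $j$, and there is only one if $j=0$. Thus $O(\N\kq^{1+\epsilon})$ choices of the data at the finite places have conductor $\kq$.

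At an infinite place, a summand $\tau|\cdot|_v^u$ contributes to $C(\pi)$ a factor $\asymp1+|\im(u)|$ if $v$ is real and $\dim\tau=1$, and a factor $\asymp(1+|k|+|\im(u)|)^2$ otherwise. In both cases, $O(y)$ pairs $(\tau,\lfloor\im(u)\rfloor)$ allow a factor at most $y$. Hence $O(y^{1+\epsilon})$ choices of the archimedean data allow a total contribution at most $y$. The number of types is therefore
\[
\ll\sum_{\N\kq\leq Q}\N\kq^{1+\epsilon}(Q/\N\kq)^{1+\epsilon}\ll Q^{2+\epsilon}.\qedhere
\]
\end{proof}

We call $\cS\subseteq\kA_n$ \emph{separated} if $\pi,\pi[t]\in\cS$ implies that $t=0$ or $|t|\geq1$. Every subset of $\kF_n$ is separated. If $\pi\in\kF_n$ and $C(\pi[t])\leq Q$, then the central character shows that $|t|\ll Q$, and hence $C(\pi)\ll Q^{O(1)}$. So by \eqref{eqn:size}, a separated set with conductors at most $Q$ satisfies
\begin{equation}
\label{eqn:crude}
|\cS|\ll Q^{O(1)}.
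\end{equation}

\subsection{Rankin--Selberg $L$-functions}

Let $\pi\in\kA_n$ and $\pi'\in\kA_{n'}$, and mark the data of $\pi'$ with primes. At each $\kp$, the function $L(s,\pi\times\pi')$ has $nn'$ local roots, some of which may be zero. By \eqref{eqn:LRS}, they have modulus at most $\N\kp^{1-\delta_n-\delta_{n'}}$. Let $a_{\pi\times\pi'}(\kp^k)$ be the sum of their $k$-th powers, so that
\[
L(s,\pi\times\pi')=\sum_\kn\frac{\lambda_{\pi\times\pi'}(\kn)}{\N\kn^s}=\exp\Big(\sum_\kp\sum_{k\geq1}\frac{a_{\pi\times\pi'}(\kp^k)}{k\N\kp^{ks}}\Big),\qquad\frac{1}{L(s,\pi\times\pi')}=\sum_\kn\frac{\mu_{\pi\times\pi'}(\kn)}{\N\kn^s}.
\]
These series converge absolutely for $\re(s)>1$. The bound for the roots shows that
\begin{equation}
\label{eqn:trivial}
\lambda_{\pi\times\pi'}(\kn),\ \mu_{\pi\times\pi'}(\kn)\ll\N\kn,\qquad|L(2+it,\pi\times\pi')|\asymp1.
\end{equation}

The archimedean factor $L(s,\pi_\infty\times\tilde\pi'_\infty)$ is the product of the $L(s+u_i+\bar{u'_j},\tau_i\otimes\bar{\tau'_j})$ over all $v\mid\infty$, $i$, and $j$. The $L$-factor of $(z/|z|)^k$ at a complex place, and of $\rho_k$ at a real place, is $\Gamma_\R(s+\frac{|k|}{2})\Gamma_\R(s+\frac{|k|}{2}+1)$. At a real place, $1$ and $\mathrm{sgn}$ have the factors $\Gamma_\R(s)$ and $\Gamma_\R(s+1)$. Moreover, $\rho_k\otimes\mathrm{sgn}=\rho_k$ and $\rho_k\otimes\rho_l=\rho_{k+l}\oplus\rho_{|k-l|}$, where $\rho_0=1\oplus\mathrm{sgn}$. It follows that
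\begin{equation}
\label{eqn:gamma}
L(s,\pi_\infty\times\tilde\pi'_\infty)=\prod_{(h,w)}\Gamma_\R(s+h+w),
\end{equation}
a product of $nn'[F:\Q]$ factors. The factors coming from $(v,i,j)$ have $w=u_i+\bar{u'_j}$, and their shifts $h\in\frac12\Z_{\geq0}$ depend only on $\tau_i$ and $\tau'_j$. Among them, $h=0$ occurs once if $\tau_i=\tau'_j$ and does not occur otherwise. Interchanging $\pi$ and $\pi'$ replaces each $(h,w)$ by $(h,\bar w)$.

Let $\Lambda(s,\pi\times\tilde\pi')=L(s,\pi_\infty\times\tilde\pi'_\infty)L(s,\pi\times\tilde\pi')$. By \cite{JPSS,MW,Shahidi}, this function is entire unless $\pi=\pi'[t]$ for some $t$, in which case its only poles are simple ones at $1-it$ and $-it$. It satisfies
\begin{equation}
\label{eqn:FE}
\Lambda(s,\pi\times\tilde\pi')=W(\pi,\pi')\,q(\pi,\pi')^{\frac12-s}\Lambda(1-s,\pi'\times\tilde\pi),
\end{equation}
where $|W(\pi,\pi')|=1$ and $q(\pi,\pi')$ is a positive integer. Also, $L(s,\pi\times\tilde\pi')$ grows at most polynomially in vertical strips \cite{GS}. We put $C(\pi\times\tilde\pi')=q(\pi,\pi')\prod_{(h,w)}(3+|h+w|)$. By Bushnell and Henniart \cite{BH} and Brumley \cite[Appendix]{Humphries},
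\begin{equation}
\label{eqn:BH}
C(\pi\times\pi')\ll C(\pi)^{n'}C(\pi')^n,\qquad C(\pi[t]\times\pi')\ll C(\pi\times\pi')(3+|t|)^{nn'[F:\Q]}.
\end{equation}
Li's theorem \cite[Theorem 2]{Li} and convexity (see \cite[Section 3]{HT}) give
\begin{equation}
\label{eqn:Li}
\mathop{\mathrm{Res}}_{s=1}L(s,\pi\times\tilde\pi)\ll C(\pi)^\epsilon,\qquad L(s,\pi\times\pi')\ll C(\pi[\im(s)]\times\pi')^{\frac12+\epsilon}.
\end{equation}
The second bound holds for $\re(s)\geq0$ whenever $L(s,\pi\times\pi')$ is entire.

\begin{lemma}
\label{lem:root}
Let $\pi$ range over the representations of one type and $\pi'$ over those of a second type, possibly the same. Then $q(\pi,\pi')$ is constant, and $W(\pi,\pi')=W_1(\pi)W_2(\pi')$ for some functions $W_1$ and $W_2$ of modulus one.
\end{lemma}

\begin{proof}
Fix a nontrivial character of $F\backslash\mathbb{A}_F$. Then $W(\pi,\pi')q(\pi,\pi')^{1/2-s}$ is the product over $v$, $i$, and $j$ of the local $\epsilon$-factors of $\tau_i\otimes\Sp(m_i)\otimes\bar{\tau'_j}\otimes\Sp(m'_j)$, evaluated at $s+u_i+\bar{u'_j}$. Each of these factors is a function $z\mapsto b_1b_2^{-z}$, where $b_1\in\CC^\times$ and $b_2>0$ depend only on the two types, and all but finitely many are identically $1$. The product therefore has the form $W_1(\pi)W_2(\pi')q^{1/2-s}$ with $q$ constant. Since $|W_1(\pi)W_2(\pi')|=1$ for all pairs, we can rescale so that $|W_1|=|W_2|=1$.
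\end{proof}

\section{Rankin--Selberg positivity}
\label{sec:positivity}

Let $\cS\subseteq\kA_n$ be finite. We regard functions on $\cS$ as column vectors, and we form the matrices
\[
\ba(\kp^k)=\big(a_{\pi\times\tilde\pi'}(\kp^k)\big)_{\pi,\pi'\in\cS},\qquad\bl(\kn)=\big(\lambda_{\pi\times\tilde\pi'}(\kn)\big)_{\pi,\pi'\in\cS}.
\]
Fix $\pi_0\in\kF_{n_0}$, and write $a_0=a_{\pi_0\times\tilde\pi_0}$ and $\lambda_0=\lambda_{\pi_0\times\tilde\pi_0}$. We use Schur's product theorem in the following form: if $0\preceq U\preceq U'$ and $0\preceq V\preceq V'$, then $0\preceq U\circ V\preceq U'\circ V'$.

The positivity of $\bl(\kn)$ underlies \cite{TZ} when $\kn$ is coprime to the conductors. Lichtman and Pascadi \cite{LP} and Pascadi and Thorner \cite{PT} established it in general; the relevant local formula is in Brumley's appendix to \cite{ST}. We recall the argument in the form that we need.

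\begin{lemma}
\label{lem:gram}
The matrices $\ba(\kp^k)$ and $\bl(\kn)$ are positive semidefinite. If $p_k$ is the vector $(a_{\pi\times\pi_0}(\kp^k))_{\pi\in\cS}$, then for $k\geq1$ and $l\geq0$,
\begin{equation}
\label{eqn:gram}
p_kp_k^*\preceq a_0(\kp^k)\ba(\kp^k),\qquad\ba(\kp^k)\circ\bl(\kp^l)\preceq(k+l)\bl(\kp^{k+l}).
\end{equation}
\end{lemma}

\begin{proof}
For $\tau\in\mathcal{T}_\kp$, let $e(\tau)$ be the number of unramified characters $\chi$ with $\tau\otimes\chi\cong\tau$. The $L$-factor of $\tau\otimes\Sp(m)\otimes\bar{\tau'}\otimes\Sp(m')$ is $1$ if $\tau\neq\tau'$, and otherwise it is
\[
\prod_{\nu=1}^{\min\{m,m'\}}\big(1-\N\kp^{-e(\tau)(s+\frac{m+m'}{2}-\nu)}\big)^{-1}.
\]
Taking logarithms, we find for $\pi$ and $\pi'$ of any ranks that
\[
a_{\pi\times\tilde\pi'}(\kp^k)=\sum_{\substack{\tau\in\mathcal{T}_\kp\\ e(\tau)\mid k}}\sum_{\nu\geq1}z_{\tau,\nu}(\pi)\bar{z_{\tau,\nu}(\pi')},\qquad z_{\tau,\nu}(\pi)=\sqrt{e(\tau)}\sum_{\substack{i\colon\tau_i=\tau\\ m_i\geq\nu}}\N\kp^{-k(u_i+\frac{m_i-\nu}{2})}.
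\]
Thus $\ba(\kp^k)$ is the Gram matrix of the vectors $z(\pi)$, while $p_k(\pi)=\langle z(\pi),z(\tilde\pi_0)\rangle$ and $a_0(\kp^k)=\|z(\tilde\pi_0)\|^2$. The first inequality in \eqref{eqn:gram} is now the Cauchy--Schwarz inequality. Newton's identity
\[
j\bl(\kp^j)=\sum_{k=1}^j\ba(\kp^k)\circ\bl(\kp^{j-k})
\]
shows by induction that $\bl(\kp^j)\succeq0$, and so $\bl(\kn)\succeq0$ by multiplicativity. Discarding all but one term of the identity gives the second inequality.
\end{proof}

The next result says that a Dirichlet coefficient of $L(s,\pi\times\pi_0)^{\pm1}$ can be absorbed into $\bl$. It requires no coprimality conditions and no bounds towards GRC.

\begin{proposition}
\label{prop:absorb}
There is a constant $B=B(n,n_0)$ with the following property. If $\kd$, $\km$, $\kn$ are nonzero integral ideals and $f(\pi)=\mu_{\pi\times\pi_0}(\kd)\lambda_{\pi\times\pi_0}(\km)$, then
\[
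(ff^*)\circ\bl(\kn)\preceq d(\kd\km\kn)^B\lambda_0(\kd\km)\,\bl(\kd\km\kn).
\]
\end{proposition}

\begin{proof}
By multiplicativity and Schur's theorem, we may assume that $\kd\km=\kp^j$ and $\kn=\kp^l$. The case $j=0$ is trivial, so let $j\geq1$. Put $r=nn_0$.

Up to sign, $f(\pi)$ is the product of an elementary and a complete symmetric polynomial in the $r$ local roots of $L(s,\pi\times\pi_0)$. It is therefore a linear combination of at most $(j+1)^r$ monomial symmetric polynomials of degree $j$, with coefficients of size at most $2^r$. By inclusion--exclusion, each monomial symmetric polynomial is a linear combination of $O(1)$ products of at most $r$ power sums, with coefficients $O(1)$. Hence
\[
f=\sum_Pc_PP,\qquad\sum_P|c_P|\ll(j+1)^r,
\]
where each $P$ is a pointwise product $p_{k_1}\cdots p_{k_m}$ with $m\leq r$ and $k_1+\cdots+k_m=j$.

Repeated use of \eqref{eqn:gram} gives
\[
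(PP^*)\circ\bl(\kp^l)\preceq(j+l)^r\Big(\prod_{i=1}^ma_0(\kp^{k_i})\Big)\bl(\kp^{j+l}).
\]
The second inequality in \eqref{eqn:gram}, applied to the set $\{\pi_0\}$, shows that the product is at most $j^r\lambda_0(\kp^j)$. Finally, $ff^*\preceq(\sum_P|c_P|)\sum_P|c_P|PP^*$ by the Cauchy--Schwarz inequality. The resulting constant is $O((j+l+1)^{4r})$. Since $j+l+1\geq2$, this is at most $(j+l+1)^B$ for a suitable $B$.
\end{proof}

\section{Proof of Theorem \ref{thm:LV}}
\label{sec:LV}

Throughout this section, $n\geq2$, $Q\geq3$, and $\cS\subseteq\kA_n$ is a nonempty separated set with $C(\pi)\leq Q$ for all $\pi\in\cS$. We write $K=K(\cS)$, and $X$ is any number with $X(\cS)\leq X\ll Q^n$. Note that $X\geq2$.

\subsection{Overview of the strategy}
\label{subsec:strategy}

This subsection is informal and ignores factors $Q^\epsilon$. Let $\Delta(N)$ be the norm of the matrix $\sum_{\N\kn\leq N}\bl(\kn)$. It majorizes the large sieve constant of $\cS$, and $\Delta(1)=|\cS|$. The bound \eqref{eqn:PT_sieve} comes from estimating each entry of this matrix separately. We compare the norms at different lengths instead.

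Put $x=2\sigma-1$. If a polynomial of length $M$ has size $M^\sigma$ on all of $\cS$, then multiplying by it gives the \emph{growth inequality}
\[
\Delta(NM)\geq M^x\Delta(N).
\]
Now suppose that $\cS$ has a single type. The functional equation \eqref{eqn:FE} transforms an entry of length $N$ into one of length $X^2/N$. Since the root numbers separate, it does so for the whole matrix at once, and we get the \emph{reflection inequality}
\[
\frac{\Delta(N)}{\sqrt N}\ll\sqrt N+\max_{y\leq X^2/N}\frac{\Delta(y)}{\sqrt y}.
\]
If $x>\frac12$, the growth inequality makes $\Delta(N)/\sqrt N$ increase like a power of $N$. Once $N$ has passed $X$, the second term is too small to account for this. Hence $\Delta(N)\ll N$ for a suitable $N$ between $X$ and $XM$, and comparison with $\Delta(N)\geq N^x|\cS|$ gives $|\cS|\ll(XM)^{1-x}$. The condition $x>\frac12$ is the source of the restriction $\sigma>\frac34$. For a set with several types, we reflect a second time and insert the bound for a single type.

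The idea of combining a functional equation with monotonicity in the length is due to Heath-Brown \cite{HB79,HB95}. Here the monotonicity, with a gain of a power, is supplied by the large values that we wish to count.

\subsection{The Gram matrix}

If $\pi_\infty$ is not tempered, the quotient of gamma factors in \eqref{eqn:FE} may have poles in $0<\re(s)\leq\frac12$. We avoid them by moving the first poles of the gamma factors into the Dirichlet series, where trivial zeros cancel them. (Trivial zeros are used for a related purpose in \cite{LP}.) In the notation of \eqref{eqn:gamma}, define matrices indexed by $\cS\times\cS$ by
\[
\mathcal{P}(s)_{\pi,\pi'}=\prod_{(h,w)\colon h=0}\frac{s+2+w}{s+w},\qquad\cL(s)_{\pi,\pi'}=\mathcal{P}(s)_{\pi,\pi'}L(s,\pi\times\tilde\pi').
\]

This modification preserves positivity. Indeed, for $\re(s)\geq1$, Frullani's integral gives
\[
\log\mathcal{P}(s)_{\pi,\pi'}=\int_1^\infty\sum_{v\mid\infty}\sum_{\tau\in\mathcal{T}_v}\Big(\sum_{i\colon\tau_i=\tau}y^{-u_i}\Big)\bar{\Big(\sum_{j\colon\tau'_j=\tau}y^{-u'_j}\Big)}\,\frac{1-y^{-2}}{y\log y}\,y^{-s}dy,
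\]
which converges absolutely by \eqref{eqn:LRS}. The density is a positive semidefinite matrix. Expand the entrywise exponential as a power series and apply Schur's theorem. This shows that $\mathcal{P}(s)=\int_{[1,\infty)}y^{-s}dH(y)$, where $dH$ is a measure with positive semidefinite values whose mass at $1$ is the all-ones matrix. Write $H(y)$ for the mass of $[1,y]$, and put
\[
G(N)=\sum_{\N\kn\leq N}\bl(\kn)\circ H(N/\N\kn),\qquad\Delta(N)=\|G(N)\|.
\]
The measure $dG$ also has positive semidefinite values, and
\[
\cL(s)=\int_{[1,\infty)}y^{-s}dG(y),\qquad\re(s)\geq2.
\]
The function $\Delta$ is nondecreasing and right-continuous, and $\Delta(1)=|\cS|$. By positivity, \eqref{eqn:LRS}, and \eqref{eqn:trivial},
\begin{equation}
\label{eqn:variation}
\int_{[1,\infty)}y^{-2}|dG(y)_{\pi,\pi'}|\leq\tfrac12\big(\cL(2)_{\pi,\pi}+\cL(2)_{\pi',\pi'}\big)\ll1.
\end{equation}
The matrix $G(N)$ of a subset of $\cS$ is the corresponding principal submatrix.

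\subsection{The growth inequality}

We consider Dirichlet polynomials
\begin{equation}
\label{eqn:polynomial}
\mathcal{D}(\pi)=\sum_{\N(\kd\km)\leq M}\alpha(\kd,\km)\mu_{\pi\times\pi_0}(\kd)\lambda_{\pi\times\pi_0}(\km),\qquad\sum_{\N(\kd\km)\leq M}|\alpha(\kd,\km)|^2\lambda_0(\kd\km)\leq M.
\end{equation}

\begin{lemma}
\label{lem:growth}
If $|\mathcal{D}(\pi)|\geq M^\sigma$ for all $\pi\in\cS$, then for all $N\geq1$,
\[
M^{2\sigma-1}\Delta(N)\ll(NM)^\epsilon\Delta(NM).
\]
\end{lemma}

\begin{proof}
Let $f_{\kd,\km}$ be the vector in Proposition \ref{prop:absorb}. That proposition, with $\kn=\mathcal{O}_F$, shows that $f_{\kd,\km}=0$ when $\lambda_0(\kd\km)=0$, so we omit such terms. By the Cauchy--Schwarz inequality,
\[
\mathcal{D}\mathcal{D}^*\preceq M\sum_{\N(\kd\km)\leq M}\frac{f_{\kd,\km}f_{\kd,\km}^*}{\lambda_0(\kd\km)}.
\]
Take the entrywise product with $G(N)$ and apply Proposition \ref{prop:absorb}. If $\kl=\kd\km\kn$, then $H(N/\N\kn)\preceq H(NM/\N\kl)$, and each $\kl$ arises from at most $d(\kl)^2$ triples. Thus
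\[
(\mathcal{D}\mathcal{D}^*)\circ G(N)\preceq M\sum_{\N\kl\leq NM}d(\kl)^{B+2}\,\bl(\kl)\circ H(NM/\N\kl).
\]
By the divisor bound, the right side has norm $O(M(NM)^\epsilon\Delta(NM))$. The left side equals $EG(N)E^*$, where $E$ is the diagonal matrix with entries $\mathcal{D}(\pi)$. Since $\|E^{-1}\|\leq M^{-\sigma}$, its norm is at least $M^{2\sigma}\Delta(N)$.
\end{proof}

\subsection{The reflection inequality}

Put $g_h(z)=\Gamma_\R(z+h)$ for $h\geq\frac12$, and $g_0(z)=z\Gamma_\R(z)/(z+2)$. Each $g_h$ is holomorphic for $\re(z)>-\frac12$, and each $1/g_h$ is entire. We have
\[
\Lambda(s,\pi\times\tilde\pi')=\cL(s)_{\pi,\pi'}\prod_{(h,w)}g_h(s+w).
\]
Hence $\cL(s)_{\pi,\pi'}$ has no poles other than those of $\Lambda(s,\pi\times\tilde\pi')$, and \eqref{eqn:FE} becomes
\begin{equation}
\label{eqn:matrix_FE}
\cL(s)=\Phi(s)\circ\cL(1-s)^{\top},\qquad\Phi(s)_{\pi,\pi'}=W(\pi,\pi')q(\pi,\pi')^{\frac12-s}\prod_{(h,w)}\frac{g_h(1-s+\bar w)}{g_h(s+w)}.
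\end{equation}
Since $|\re(w)|\leq1-2\delta_n$, the matrix $\Phi(s)$ is holomorphic for $\re(s)<\frac12+2\delta_n$.

Fix $b\geq1$. Let $-b\leq\re(s)\leq\frac12$ and $t=\im(s)$, and let $|\zeta|,|\zeta'|\leq\delta_n$. Then
\begin{equation}
\label{eqn:stirling}
\frac{g_h(1-s+\bar w+\zeta')}{g_h(s+w+\zeta)}\ll(3+|h+w+it|)^{\frac12-\re(s)+\frac{|\zeta|+|\zeta'|}{2}}.
\end{equation}
To see this, conjugate the argument of the numerator, which has real part at least $-\frac12+\delta_n$. It then differs from the argument of the denominator by the bounded quantity $1-2\re(s)+\bar{\zeta'}-\zeta$, and Stirling's formula applies. In particular,
\begin{equation}
\label{eqn:Phi_entry}
\Phi(s)_{\pi,\pi'}\ll\big(X^2(3+|t|)^{n^2[F:\Q]}\big)^{\frac12-\re(s)}.
\end{equation}

Let $\cS_1,\ldots,\cS_K$ be the partition of $\cS$ by type. By a \emph{block} of a matrix we mean its restriction to some $\cS_k\times\cS_{k'}$.

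\begin{lemma}
\label{lem:multiplier}
If every block of $U$ has norm at most $1$, then for $t\in\R$,
\[
\|\Phi(\tfrac12+it)\circ U\|\ll Q^\epsilon K(3+|t|)^{n^2[F:\Q]}.
\]
\end{lemma}

\begin{proof}
For a rectangular matrix $V$, put $\|V\|_{\mathrm{m}}=\sup_{\|U\|\leq1}\|V\circ U\|$. This norm is submultiplicative for $\circ$. A matrix with entries $f_1(\pi)f_2(\pi')$ has $\|\cdot\|_{\mathrm{m}}\leq\max|f_1|\max|f_2|$.

Let $r=\delta_n/(4\log Q)$. Divide each $\cS_k$ into $O((\log Q)^{2n[F:\Q]})$ cells, on each of which every archimedean exponent $u_i$ varies by at most $r$. Choose a base point in each cell, and restrict $\Phi(s)$, with $s=\frac12+it$, to a pair of cells. By Lemma \ref{lem:root}, the factor $W(\pi,\pi')q(\pi,\pi')^{-it}$ has $\|\cdot\|_{\mathrm{m}}\leq1$.

Consider one of the quotients in \eqref{eqn:matrix_FE}. On the pair of cells, $h$ is constant and $w=w_0+V_{\pi,\pi'}$, where $w_0$ is the value at the base points. Here $V_{\pi,\pi'}$ is the sum of a function of $\pi$ and a function of $\pi'$, both bounded by $r$. Therefore $\|V\|_{\mathrm{m}},\|\bar V\|_{\mathrm{m}}\leq2r$. The function
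\[
(\zeta,\zeta')\mapsto\frac{g_h(1-s+\bar{w_0}+\zeta')}{g_h(s+w_0+\zeta)}=\sum_{j,l\geq0}c_{j,l}\,\zeta^j\zeta'^{\,l}
\]
is holomorphic for $|\zeta|,|\zeta'|\leq4r$. It is $O(3+|t|)$ there, by \eqref{eqn:stirling} and the bound $|h+w_0|\leq X^2\ll Q^{2n}$. Cauchy's estimates give $c_{j,l}\ll(3+|t|)(4r)^{-j-l}$. Substituting $V$ and $\bar V$ entrywise, we see that the quotient has $\|\cdot\|_{\mathrm{m}}\ll3+|t|$.

Thus the restriction of $\Phi(s)\circ U$ to any pair of cells has norm $O((3+|t|)^{n^2[F:\Q]})$. The norm of the whole matrix is at most this bound times the number of cells, which is $O(Q^\epsilon K)$.
\end{proof}

Let $\Delta_k$ be the function $\Delta$ of the set $\cS_k$, and put $\Delta^\flat=\max_k\Delta_k$.

\begin{lemma}
\label{lem:reflection}
Fix $\epsilon>0$. If $N\geq X$, then
\[
\Delta(N)-\Delta(N/2)\ll Q^\epsilon N+Q^\epsilon K\sqrt N\max_{1\leq y\leq Q^\epsilon X^2/N}\frac{\Delta^\flat(y)}{\sqrt y},
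\]
where an empty maximum is zero.
\end{lemma}

\begin{proof}
Fix a smooth $\phi\geq0$ of compact support in $(0,\infty)$ with $\phi\geq1$ on $[\frac12,1]$. Its Mellin transform $\hat\phi$ is entire and decays rapidly in vertical strips. By positivity, $\Delta(N)-\Delta(N/2)$ is at most the norm of
\[
\int_{[1,\infty)}\phi(y/N)\,dG(y)=\frac{1}{2\pi i}\int_{(2)}\cL(s)\hat\phi(s)N^sds.
\]
We move the contour to $\re(s)=-b$, where $b$ is large in terms of $\epsilon$.

There are residues only in the entries with $\pi=\pi'[t]$, and for these $\cL(s)_{\pi,\pi'}=\cL(s+it)_{\pi',\pi'}$. The residue of $\cL(s)_{\pi',\pi'}$ at $1$ is $O(Q^\epsilon)$ by \eqref{eqn:LRS} and \eqref{eqn:Li}. Its residue at $0$ is $O(Q^\epsilon X)$ by \eqref{eqn:matrix_FE} and \eqref{eqn:Phi_entry}. The entry therefore receives a contribution $O(Q^\epsilon N(1+|t|)^{-2})$. Since $\cS$ is separated, the matrix of these contributions has absolute row and column sums $O(Q^\epsilon N)$, and so its norm is $O(Q^\epsilon N)$.

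Put $N_1=Q^\epsilon X^2/N$, so that $N_1\leq Q^\epsilon X$. On the new contour we apply \eqref{eqn:matrix_FE} and write
\[
\cL(1-s)=U(s)+\int_{y>N_1}y^{s-1}dG(y),\qquad U(s)=\int_{1\leq y\leq N_1}y^{s-1}dG(y).
\]
By \eqref{eqn:variation} and \eqref{eqn:Phi_entry}, the range $y>N_1$ contributes to each entry
\[
\ll X^{1+2b}N^{-b}N_1^{1-b}=XN_1Q^{-b\epsilon}.
\]
In view of \eqref{eqn:crude}, this part has norm $O(1)$ when $b$ is large.

The remaining integrand $(\Phi(s)\circ U(s)^\top)\hat\phi(s)N^s$ is holomorphic for $\re(s)\leq\frac12$, and we move its contour to $\re(s)=\frac12$. If $f$ is a function with $|f|\leq1$, then positivity and the Cauchy--Schwarz inequality show that the $(k,k')$ block of $\int_{[1,y]}f\,dG$ has norm at most $\sqrt{\Delta_k(y)\Delta_{k'}(y)}\leq\Delta^\flat(y)$. After a dyadic decomposition, it follows that every block of $U(\frac12+it)$, and hence of its transpose, has norm
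\[
\ll(\log Q)\max_{1\leq y\leq N_1}\frac{\Delta^\flat(y)}{\sqrt y}.
\]
Lemma \ref{lem:multiplier} and the decay of $\hat\phi$ complete the proof.
\end{proof}

\subsection{A large values estimate}

Theorem \ref{thm:LV} is the special case of the next result in which $\pi_0$ is trivial and $\alpha(\kd,\km)$ is supported on $\kd=\mathcal{O}_F$.

\begin{theorem}
\label{thm:LV_general}
Fix $\frac34<\sigma\leq1$ and $\epsilon,\eta>0$. Let $Q^\eta\leq M\leq Q^{1/\eta}$, and let $\mathcal{D}$ be as in \eqref{eqn:polynomial}. If $|\mathcal{D}(\pi)|\geq M^\sigma$ for all $\pi\in\cS$, then
\[
|\cS|\ll Q^\epsilon\big(MXK^{\frac{1}{2\sigma-1}}\big)^{2(1-\sigma)}.
\]
\end{theorem}

\begin{proof}
By \eqref{eqn:crude}, we may assume that $Q$ is large. Fix $x$ with $\frac12<x<2\sigma-1$, and put
\[
Y_0=XQ^{3\epsilon/(2x-1)},\qquad Y_1=Y_0K^{1/x}.
\]
We have $Y_1\leq Q^{O(1)}\leq M^{O(1)}$. Lemma \ref{lem:growth}, used with a sufficiently small exponent, therefore gives
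\begin{equation}
\label{eqn:growth}
\Delta(NM)\geq M^x\Delta(N),\qquad1\leq N\leq Y_1.
\end{equation}
The same holds for each $\Delta_k$, since the hypothesis passes to subsets. For $Y\in\{Y_0,Y_1\}$, define
\[
\Omega(Y)=\max_{1\leq N\leq YM}\frac{\Delta(N)}{N^x},\qquad\Omega_k=\max_{1\leq N\leq Y_0M}\frac{\Delta_k(N)}{N^x}.
\]

By upper semicontinuity, there is a largest $N$ at which the maximum $\Omega(Y)$ is attained. We must have $N>Y$, for otherwise \eqref{eqn:growth} would show that it is also attained at $NM$. Maximality also gives $\Delta(N/2)\leq2^{-x}\Delta(N)$, so that
\[
\Delta(N)-\Delta(N/2)\gg\Omega(Y)N^x.
\]
On the other hand, if $1\leq y\leq Q^\epsilon X^2/N$, then $y\leq Y_0$, and since $x>\frac12$,
\[
\frac{\Delta^\flat(y)}{\sqrt y}\leq\Big(\frac{Q^\epsilon X^2}{N}\Big)^{x-\frac12}\max_k\Omega_k.
\]
Insert these two bounds into Lemma \ref{lem:reflection} and divide by $N^x$. As $Y<N\leq YM$, we obtain
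\begin{equation}
\label{eqn:recursion}
\Omega(Y)\ll Q^\epsilon(YM)^{1-x}+Q^{2\epsilon}K\Big(\frac XY\Big)^{2x-1}\max_k\Omega_k.
\end{equation}

We first apply \eqref{eqn:recursion} with $\cS_k$ in place of $\cS$, with the same $X$, and with $Y=Y_0$. There is then only one type, and the inequality reads
\[
\Omega_k\ll Q^\epsilon(Y_0M)^{1-x}+Q^{-\epsilon}\Omega_k.
\]
For large $Q$ the last term can be absorbed on the left, so $\Omega_k\ll Q^\epsilon(Y_0M)^{1-x}$ uniformly in $k$.

We now apply \eqref{eqn:recursion} to $\cS$ itself with $Y=Y_1$. Since $K\cdot K^{-(2x-1)/x}=K^{(1-x)/x}$, we find that
\[
|\cS|=\Delta(1)\leq\Omega(Y_1)\ll Q^\epsilon\big(MY_0K^{1/x}\big)^{1-x}.
\]
Each of $M$, $X$, and $K$ is at most a fixed power of $Q$. The theorem follows on taking $x$ close to $2\sigma-1$ and rescaling $\epsilon$.
\end{proof}

\section{Proof of Theorems \ref{thm:ZDE}, \ref{thm:ZDE_general}, and \ref{thm:GRC}}
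\label{sec:ZDE}

\subsection{Detecting zeros}

Twisting by $|\det|^{i\gamma}$ moves a zero to the real axis, so it suffices to treat real zeros. We use the classical method of zero detection \cite{Montgomery} with a very short mollifier. This keeps the exponent of $Q$ in the length $M$ independent of $n$.

\begin{proposition}
\label{prop:zeros}
Fix $n\geq2$, $\pi_0\in\kF_{n_0}$, $\frac34<\sigma\leq1$, and $\epsilon>0$. Let $\cS\subseteq\kA_n$ be separated, with $C(\pi)\leq Q$ for all $\pi\in\cS$. Suppose that for each $\pi\in\cS$, the function $L(s,\pi\times\pi_0)$ is entire and has a zero in $[\sigma,1]$. Then
\[
|\cS|\ll Q^\epsilon\big(Q^{\frac{n_0}{2\sigma}}X(\cS)K(\cS)^{\frac{1}{2\sigma-1}}\big)^{2(1-\sigma)}.
\]
\end{proposition}

\begin{proof}
Fix a small $\eta>0$, and assume, as we may, that $Q$ is large. Put $R=Q^\eta$ and $Z=Q^{n_0/(2\sigma)+4\eta}$. Fix a smooth $\psi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Its Mellin transform $\hat\psi$ has a simple pole at $0$ and no other poles.

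Let $\pi\in\cS$, let $\beta\in[\sigma,1]$ be its zero, and write $\lambda$ and $\mu$ for $\lambda_{\pi\times\pi_0}$ and $\mu_{\pi\times\pi_0}$. The zero cancels the pole of $\hat\psi$. Hence for any $y>0$, \eqref{eqn:BH} and \eqref{eqn:Li} give
\[
\sum_\km\frac{\lambda(\km)}{\N\km^\beta}\psi\Big(\frac{\N\km}{y}\Big)=\frac{1}{2\pi i}\int_{(-\beta)}L(\beta+s,\pi\times\pi_0)\hat\psi(s)y^sds\ll y^{-\beta}Q^{\frac{n_0+\eta}{2}}.
\]
Take $y=Z/\N\kd$, multiply by $\mu(\kd)\N\kd^{-\beta}$, and sum over $\N\kd\leq R$. By \eqref{eqn:trivial},
\[
\sum_{\N\kd\leq R}\sum_\km\frac{\mu(\kd)\lambda(\km)}{\N(\kd\km)^\beta}\psi\Big(\frac{\N(\kd\km)}{Z}\Big)\ll R^2Z^{-\sigma}Q^{\frac{n_0+\eta}{2}}\leq Q^{-\eta/2}.
\]
The terms with $\N(\kd\km)\leq R$ sum to exactly $1$. There is therefore an $M=2^jR$ with $j\geq1$ and $M\leq4Z$ such that the terms with $M/2<\N(\kd\km)\leq M$ have a sum of modulus $\gg1/\log Q$.

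To remove the dependence of the coefficients on $\beta$, we write this sum as
\[
M^{-\beta}\sum_{k\geq0}\frac{\beta^k}{k!}\mathcal{D}_{j,k}(\pi),\qquad\mathcal{D}_{j,k}(\pi)=\sum_{\substack{\N\kd\leq R\\ M/2<\N(\kd\km)\leq M}}\mu(\kd)\lambda(\km)\,\psi\Big(\frac{\N(\kd\km)}{Z}\Big)\Big(\log\frac{M}{\N(\kd\km)}\Big)^k.
\]
By \eqref{eqn:trivial}, $\mathcal{D}_{j,k}(\pi)\ll M^3$ uniformly in $k$, so the terms with $k>\log Q$ are negligible. Thus $|\mathcal{D}_{j,k}(\pi)|\gg M^\sigma/\log Q$ for some $k\leq\log Q$.

The weights in $\mathcal{D}_{j,k}$ are bounded by $1$ and do not depend on $\pi$. Since $\pi_0$ is fixed, $\sum_{\N(\kd\km)\leq M}\lambda_0(\kd\km)\ll M^{1+\eta}$. So $\mathcal{D}=M^{-\eta}\mathcal{D}_{j,k}$ satisfies \eqref{eqn:polynomial}, and $|\mathcal{D}(\pi)|\geq M^{\sigma-2\eta}$. We partition $\cS$ into $O((\log Q)^2)$ subsets according to $(j,k)$ and apply Theorem \ref{thm:LV_general} to each, with $\sigma-2\eta$ in place of $\sigma$. The proposition follows when $\eta$ is small enough.
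\end{proof}

\subsection{Proof of Theorems \ref{thm:ZDE} and \ref{thm:ZDE_general}}

Let $\cS\subseteq\kF_n(Q)\setminus\{\tilde\pi_0\}$, so that $L(s,\pi\times\pi_0)$ is entire for $\pi\in\cS$. Let $j$ be an integer with $|j|\leq T+1$. By Jensen's formula, \eqref{eqn:trivial}, and \eqref{eqn:Li}, each $L(s,\pi\times\pi_0)$ has $O(\log(3QT))$ zeros $\beta+i\gamma$ with $\beta\geq\sigma$ and $j\leq\gamma<j+1$. For each $\pi\in\cS$ that has such a zero, choose one, and let $\cS^{(j)}$ be the set of the resulting twists $\pi[\gamma]$. Then
\begin{equation}
\label{eqn:boxes}
\sum_{\pi\in\cS}N_{\pi\times\pi_0}(\sigma,T)\ll\log(3QT)\sum_{|j|\leq T+1}|\cS^{(j)}|.
\end{equation}
Each $\pi[\gamma]$ has conductor $O(Q_1)$, where $Q_1=QT^{n[F:\Q]}$, and $L(s,\pi[\gamma]\times\pi_0)$ vanishes at $\beta\in[\sigma,1]$.

\begin{proof}[Proof of Theorem \ref{thm:ZDE}]
Take $\cS=\kF_n(Q)$ and $\pi_0$ trivial. Let $\cS'$ be the union of the $\cS^{(j)}$ over even $j$, or the union over odd $j$. It is a disjoint union, and it is separated. By \eqref{eqn:BH} and Proposition \ref{prop:zeros},
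\begin{equation}
\label{eqn:almost}
|\cS'|\ll Q_1^\epsilon\big(Q_1^{n+\frac{1}{2\sigma}}K(\cS')^{\frac{1}{2\sigma-1}}\big)^{2(1-\sigma)}.
\end{equation}
Lemma \ref{lem:types} gives $K(\cS')\ll Q_1^{2+\epsilon}$, and \eqref{eqn:ZDE} follows from \eqref{eqn:boxes}. By \eqref{eqn:size}, we may take $A=2(n+5)/(n+1)$ in \eqref{eqn:A}.

For the last assertion, put $y=2(1-\sigma)$, so that $(n+2)y\leq\frac12$. Insert the trivial bound $K(\cS')\leq|\cS'|$ into \eqref{eqn:almost} and solve for $|\cS'|$. This gives $|\cS'|\ll Q_1^{\omega y+\epsilon}$, where
\[
\omega=\Big(n+\frac{1}{2-y}\Big)\frac{1-y}{1-2y}\leq\frac{n+\frac12-ny}{1-2y}\leq n+1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ZDE_general}]
Each $\cS^{(j)}$ is separated, and the ordinates used to define it differ by at most $1$. Hence $X(\cS^{(j)})\ll X(\cS)$ by \eqref{eqn:BH}. Twisting by $|\det|^{i\gamma}$ adds $i\gamma$ to every $u_i$ in \eqref{eqn:parameter}, so each type in $\cS$ gives rise to $O(1)$ types in $\cS^{(j)}$. We apply Proposition \ref{prop:zeros} to each $\cS^{(j)}$ and use \eqref{eqn:boxes}.
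\end{proof}

\subsection{Proof of Theorem \ref{thm:GRC}}

Fix a small $\eta>0$, and assume that $Q$ is large. Let $k$ be the least integer with $M=\N\kp^k\geq Q^\eta$. Suppose that $|\alpha_{1,\pi}(\kp)|\geq\N\kp^\theta$. Compare the coefficients of $z^k$ in
\[
\frac{1}{1-\alpha_{1,\pi}(\kp)z}=\prod_{j=2}^n(1-\alpha_{j,\pi}(\kp)z)\sum_{l\geq0}\lambda_\pi(\kp^l)z^l.
\]
Since $\kp$ is fixed, the finite product has coefficients $O(1)$. Hence $|\lambda_\pi(\kp^{k-i})|\gg M^\theta$ for some $0\leq i<n$. For each $i$, apply Theorem \ref{thm:LV} to the corresponding subset of $\cS$, with $\sigma=\frac12+\theta-\eta$ and with the single nonzero coefficient $\alpha(\kp^{k-i})=\sqrt M$. As $M\ll Q^\eta$, the theorem follows when $\eta$ is small enough. \qed

\end{document}
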